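\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\ms}{\medskip}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\H}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cY}{\mathcal Y}
\newcommand{\sm}{\setminus}
\newcommand{\wt}{\widetilde}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title[The F. and M. Riesz theorem in codimension two]{Harmonic measure on connected sets in $\R^3$: the F. and M. Riesz theorem in codimension two}
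\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract.}
Let $\Gamma\subset\R^3$ be closed, connected and unbounded, let $\delta$ be the distance to $\Gamma$, and let $\omega^X$ be the harmonic measure for the operator $\dv\delta^{-1}\nabla$ of David, Feneuil, and Mayboroda. With no further assumption on $\Gamma$, we prove that $\omega^X(E)\le C(\H^1_\infty(E)/\delta(X))^\alpha$, where $C$ and $\alpha>0$ are absolute constants. We also show that harmonic measure and length are mutually absolutely continuous on every curve of finite length in $\R^3$, and that on any continuum the part of the harmonic measure carried by a set of finite length is rectifiable. The Gauss--Bonnet theorem, applied to level surfaces, takes the place of conformal mapping.

\ms\noindent{\bf R\'esum\'e en Fran\c cais.}
Pour tout ferm\'e connexe $\Gamma\subset\R^3$ non r\'eduit \`a un point, la mesure harmonique associ\'ee \`a $\dv\dist(\cdot,\Gamma)^{-1}\nabla$ ne charge ni les ensembles de longueur nulle, ni les ensembles purement non rectifiables de longueur finie. Si $\Gamma$ est de longueur finie, elle est \'equivalente \`a la longueur. Aucune r\'egularit\'e d'Ahlfors n'est suppos\'ee.

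\ms\noindent{\bf Key words/Mots cl\'es.}
F. and M. Riesz theorem, higher codimension, rectifiability, Gauss--Bonnet theorem / Th\'eor\`eme de F. et M. Riesz, codimension sup\'erieure, rectifiabilit\'e, th\'eor\`eme de Gauss--Bonnet.

\tableofcontents

\section{Introduction}

In the plane, much can be said about harmonic measure as soon as the boundary is connected. If the boundary has finite length, harmonic measure and length have the same null sets. This is the theorem of F. and M. Riesz \cite{RR}, which Lavrent'ev made quantitative \cite{Lv}. Without any assumption on the length, harmonic measure vanishes on sets of dimension less than $1$ (Makarov \cite{Mak}), it is absolutely continuous on every rectifiable curve (Bishop and Jones \cite{BJ}), and its absolutely continuous part is rectifiable (Pommerenke \cite{Po}). The proofs use conformal mapping. The last of these results extends to the Laplacian in $\R^n$ \cite{AHM3TV}, but the first one already fails for topological spheres in $\R^3$ \cite{Z}, \cite{Wu}. Accordingly, the theorem of Dahlberg \cite{Dah} and its descendants, such as \cite{DJ}, \cite{Se}, \cite{AAM}, \cite{AHMMT}, place scale-invariant geometric conditions on the boundary or on the relevant piece of it.

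For an Ahlfors regular set $\Gamma\subset\R^n$ of dimension $d<n-1$, David, Feneuil, and Mayboroda \cite{DFM1}, \cite{DFM2} defined a harmonic measure by means of the operator $\dv D^{d+1-n}\nabla$, where $D$ is comparable to the distance to $\Gamma$. They proved that it is $A_\infty$ with respect to $\H^d$ on Lipschitz graphs with small constant, when $D$ is a suitably regularized distance or, if $d=1$, the distance itself \cite{DFM1}, \cite{DFM3}. David and Mayboroda \cite{DM} and Feneuil \cite{Fe} extended the result for the regularized distance to all uniformly rectifiable sets. In the other direction, David, Engelstein, and Mayboroda \cite{DEM} found, when $d<n-2$, a regularized distance for which the $A_\infty$ property holds whether or not $\Gamma$ is rectifiable. All these theorems assume Ahlfors regularity, so they do not apply to a general curve of finite length.

We show here that the four planar theorems recalled above hold for this harmonic measure when $n=3$ and $d=1$. Let $\Gamma\ne\R^3$ be a nonempty closed set in $\R^3$, and set
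\begin{equation}\label{1.1}
\Omega=\R^3\sm\Gamma,\qquad \delta(X)=\dist(X,\Gamma),\qquad L=\dv\delta^{-1}\nabla .
\end{equation}
Our only assumption is that
\begin{equation}\label{1.2}
\text{every connected component of $\Gamma$ is unbounded.}
\end{equation}
In particular $\Gamma$ may have any dimension between $1$ and $3$. We check in Section \ref{S2} that the Dirichlet problem for $L$ defines probability measures $\omega^X$ on $\Gamma$. They are the measures of \cite{DFM1} when $\Gamma$ is Ahlfors regular of dimension $1$. We write $\H^1_\infty(E)$ for the infimum of $\sum\diam U_i$ over the countable coverings $\{U_i\}$ of $E$.

\begin{thm}\label{T1}
There are absolute constants $C$ and $\alpha>0$ such that, whenever $\Gamma$ satisfies \eqref{1.2}, $X\in\Omega$, and $E\subset\Gamma$ is a Borel set,
\[
\omega^X(E)\le C\Big(\frac{\H^1_\infty(E)}{\delta(X)}\Big)^{\alpha}.
\]
\end{thm}

Thus $\omega^X$ never charges a set of zero length. This contains the analogues of the statements of Makarov and of Bishop and Jones. It is stronger than what holds in the plane, where the harmonic measure of a Jordan domain can live on a set of zero length \cite{Mak}. The next result is the F. and M. Riesz theorem, with a bound that does not depend on the curve.

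\begin{thm}\label{T2}
Suppose that $\Gamma$ satisfies \eqref{1.2} and has locally finite length. Then $\omega^X$ and $\H^1_{\vert\Gamma}$ are mutually absolutely continuous for every $X\in\Omega$, and the density $k^X=d\omega^X/d\H^1$ satisfies $\int_\Gamma (k^X)^{1+\alpha}d\H^1\le C\delta(X)^{-\alpha}$.
\end{thm}

We also obtain the free boundary converse.

\begin{thm}\label{T3}
Suppose that $\Gamma$ satisfies \eqref{1.2}, and let $E\subset\Gamma$ be a Borel set with $\H^1(E)<\infty$. If $E$ is purely unrectifiable, then $\omega^X(E)=0$ for all $X\in\Omega$. Consequently, if $\H^1_{\vert E}\ll\omega^X$ for some $X$, then $E$ is rectifiable.
\end{thm}

The qualitative statements are local, and so they extend to bounded sets.

\begin{cor}\label{C4}
Let $\Gamma\subset\R^3$ be compact and connected, with more than one point. Then $\omega^X$ vanishes on sets of zero length and on purely unrectifiable sets of finite length. If $\H^1(\Gamma)<\infty$, then $\omega^X$ and $\H^1_{\vert\Gamma}$ are mutually absolutely continuous.
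\end{cor}

The exact form of $L$ matters. By rotating the planar examples of \cite{CFK} around a line, one sees that Theorem \ref{T1} fails for matrices that are merely comparable to $\delta^{-1}I$. The proof also uses the dimension of the ambient space, and we do not know whether the theorems hold for $\dv\delta^{2-n}\nabla$ in $\R^n$, $n\ge4$.

Let us describe the argument. As in the work of Carleson \cite{Ca} and of Jones and Wolff \cite{JW}, we estimate the integral of $\log|\nabla G|$ against the flux of the Green function $G$. Because of \eqref{1.2}, a level set of $G$ cannot break into many small spheres, and the Gauss--Bonnet theorem bounds its total curvature from above (Section \ref{S3}). This use of Gauss--Bonnet comes from the study of scalar curvature \cite{Ge}, \cite{St}, \cite{MW}, \cite{AMO}. The curvature of level sets also appears in the upper bounds of Badger and Jain \cite{BaJ} for the dimension of the classical harmonic measure.

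The resulting inequality would suffice if $\nabla G$ pointed in the direction of $\nabla\delta$. In Section \ref{S4} we make up for the angle between them by adding the divergence of an explicit vector field, and we get a logarithmic estimate with a square function to spare. In Section \ref{S5} we spend this square function to replace the logarithm by a small power. The theorems are deduced in Section \ref{S6}.

\section{The harmonic measure and the Green function}\label{S2}

We assume \eqref{1.2} until the proof of Corollary \ref{C4}. The letters $C$ and $c$ denote positive absolute constants, unless otherwise stated. Solutions, subsolutions ($Lu\ge0$) and supersolutions are continuous and lie in $W^{1,2}_{loc}$. Set $N=\nabla\delta$, so that $|N|=1$ almost everywhere in $\Omega$. Since $|X|^2-\delta(X)^2$ is convex,
\begin{equation}\label{2.1}
\nabla^2\delta\le\delta^{-1}(I-N\otimes N),\quad\text{and hence}\quad\dv(\delta^{-2}N)\le0,
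\end{equation}
as distributions in $\Omega$. The equation $Lu=0$ reads $\Delta u=\delta^{-1}N\cdot\nabla u$. So the Harnack inequality and the interior $W^{2,p}$ estimates of \cite{GT} hold uniformly on the balls $B(X,\delta(X)/2)$.

By a \emph{cube} we mean a maximal closed dyadic cube $W$ such that $\dist(W,\Gamma)\ge100\diam W$. We denote its center by $X_W$ and its side length by $\ell(W)$. The dilated cube $W^*=\frac{11}{10}W$ meets only the cubes that touch $W$. We fix a smooth partition of unity $\{\varphi_W\}$ on $\Omega$, with $\supp\varphi_W\subset W^*$ and $|\nabla^j\varphi_W|\le C\ell(W)^{-j}$ for $j\le2$. Distances between cubes are counted in the graph where two cubes are neighbors when they touch. This graph has bounded degree. For a family $\cS$ of cubes, let $\cS_k$ be the family of cubes within distance $k$ of $\cS$, let $\partial\cS$ be the family of cubes of $\cS$ that have a neighbor outside $\cS$, and set $\zeta_\cS=\sum_{W\in\cS}\varphi_W$.

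The first two lemmas are of a known type; see \cite{Le}, \cite{An}, and the boundary Poincar\'e inequality of \cite{DFM1}.

\begin{lem}\label{Hardy}
For $u\in W^{1,2}$ with compact support in $\Omega$,
\begin{equation}\label{2.2}
\int|u|\,\delta^{-3}\le C\int|\nabla u|\,\delta^{-2}\qquad\text{and}\qquad\int u^2\delta^{-3}\le C\int|\nabla u|^2\delta^{-1}.
\end{equation}
\end{lem}

\begin{proof}
We may assume that $u$ is smooth. Let $B=B(x,r)$, with $x\in\Gamma$. By \eqref{1.2}, for each $t\in(0,r)$ there is $z\in\Gamma$ with $|z-x|=t$. Since $u(z)=0$,
\[
\fint_B|u|\le C\int_B\frac{|\nabla u(Y)|}{|Y-z|^2}\,dY\le C\int_B\frac{|\nabla u(Y)|\,dY}{\delta(Y)^2+(|Y-x|-t)^2}.
\]
We average in $t$ and get $\fint_B|u|\le Cr^{-1}\int_B|\nabla u|\delta^{-1}$. Cover $\{r/4\le\delta<r/2\}$ by such balls with bounded overlap, sum over the balls, and then sum over $r\in2^{\mathbb Z}$. This gives the first inequality. The second follows by applying the first to $u^2$.
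\end{proof}

\begin{lem}\label{decay}
There is an absolute constant $\eta>0$ with the following property. Let $x\in\Gamma$, and let $u\ge0$ be a bounded subsolution in $\Omega\cap B(x,r)$ that tends to $0$ on $\Gamma\cap B(x,r)$. Then $u\le C(\delta/r)^\eta\sup u$ on $\Omega\cap B(x,r/4)$.
\end{lem}

\begin{proof}
Take $r=1$ and $u\le1$. By considering $(u-s)_+$, we may assume that $u$ vanishes near $\Gamma\cap B(x,1)$. Let $f$ be a standard cutoff supported in $B(x,1)$ and equal to $1$ on $B(x,1/2)$, and set $\xi=f^2\delta^{-\eta}$. Testing with $u\xi^2$ gives $\int|\nabla(u\xi)|^2\delta^{-1}\le\int u^2|\nabla\xi|^2\delta^{-1}$. Hence, by \eqref{2.2},
\[
\int u^2f^4\delta^{-3-2\eta}\le C\int u^2(\eta^2f^4+f^2\delta^2)\,\delta^{-3-2\eta}.
\]
Take $\eta\le1/2$ so small that $C\eta^2\le1/4$, and write $Cf^2\delta^2\le f^4/4+C^2\delta^4$. We find that the left-hand side is at most an absolute constant. Moser's estimate on the balls $B(X,\delta(X)/2)$ completes the proof.
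\end{proof}

Letting $r\to\infty$ gives the maximum principle: a bounded nonnegative subsolution in $\Omega$ that tends to $0$ on $\Gamma$ vanishes.

Exhaust $\Omega$ by smooth open sets $\Omega_k\Subset\Omega$. For $f\in C_c(\R^3)$, let $u_k$ solve $Lu_k=0$ in $\Omega_k$, with $u_k=f$ outside. Lemma \ref{decay}, applied to $(\pm(u_k-f(x))-\osc_{B(x,r)}f)_+$, gives
\[
|u_k(X)-f(x)|\le\osc_{B(x,r)}f+C(|X-x|/r)^\eta\|f\|_\infty\quad\text{for }x\in\Gamma,\ r>0.
\]
So the $u_k$ converge to the unique bounded solution $u_f$ with boundary values $f$. We define $\omega^X$ by $u_f(X)=\int_\Gamma f\,d\omega^X$. The last estimate shows that
\begin{equation}\label{2.3}
\omega^X(B(x,r))\ge1-C(|X-x|/r)^\eta\quad\text{for }x\in\Gamma,
\end{equation}
and in particular $\omega^X$ is a probability measure. Suppose that $E\subset\Gamma$ is compact and that $v$ is a subsolution with $0\le v\le1$. By comparison with $u_f$ for $f\ge{\bf 1}_E$,
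\begin{equation}\label{2.4}
\text{if $v$ tends to $0$ on $\Gamma\sm E$, then }v(X)\le\omega^X(E)\text{ for }X\in\Omega.
\end{equation}

Now fix a pole $X_0$ and write $\omega=\omega^{X_0}$. By scaling we assume that $\delta(X_0)=1$. We also assume that $\Omega$ is connected, since adding the other components to $\Gamma$ preserves \eqref{1.2} and does not change $\omega$. Let $G_k$ be the symmetric Green function of $-L$ in $\Omega_k$, extended by $0$, and let $G$ be the increasing limit of $G_k(X_0,\cdot)$. Set $G_W=G(X_W)$.

\begin{lem}
If $0<\delta(Y)<1/2$, then
\begin{equation}\label{2.5}
G(Y)\le C\omega(B(Y,C\delta(Y)))\qquad\text{and}\qquad G(Y)\le C\delta(Y)^\eta.
\end{equation}
There is an absolute constant $A_0\ge3$ such that, for $x\in\Gamma$, $r\le1/4$, and $\ell>0$,
\begin{equation}\label{2.6}
\sum_{W\cap B(x,r)\ne\emptyset,\ \ell(W)=\ell}G_W\le C\omega(B(x,A_0r)).
\end{equation}
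Finally, if $f\in C_c^\infty(\R^3)$ is supported in $\{\delta<1/4\}$, then
\begin{equation}\label{2.7}
\int_\Gamma f\,d\omega=-\int_\Omega\delta^{-1}\nabla G\cdot\nabla f.
\end{equation}
\end{lem}

\begin{proof}
Let $B=B(Y,\delta(Y)/4)$ and $t=\min_{\partial B}G_k(\cdot,Y)$, with $k$ large. The function $u=\min(G_k(\cdot,Y),t)$ equals $t$ on $B$, and $\int|\nabla u|^2\delta^{-1}=t$. So $t\le C$ by \eqref{2.2}, and $G_k(\cdot,Y)\le C$ on $\partial B$ by Harnack's inequality. By \eqref{2.3} and the maximum principle, $G_k(X,Y)\le C\omega^X(B(Y,C\delta(Y)))$ for $X\in\Omega_k\sm B$. This gives the first part of \eqref{2.5}, and \eqref{2.6} follows by bounded overlap. The second part of \eqref{2.5} follows from Lemma \ref{decay}, applied to $G_k(X_0,\cdot)$ with $r=1/2$.

Next, $u_k(X_0)=-\int\delta^{-1}\nabla G_k(X_0,\cdot)\cdot\nabla f$. By Caccioppoli's inequality, a cube $W$ contributes at most $C\ell(W)G_W\sup_W|\nabla f|$ to this integral. These bounds are summable by \eqref{2.6}, and we get \eqref{2.7} in the limit.
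\end{proof}

For the cubes $W\subset\{\delta<1/2\}$, the interior estimates give
\begin{equation}\label{2.8}
\begin{gathered}
G\approx G_W\ \text{ and }\ \delta|\nabla G|\le CG\ \text{ on }W^*,\\
\ell(W)^{3/2}[\nabla G]_{C^{1/2}(W^*)}+\fint_{W^*}\delta^2|\nabla^2G|\le CG_W.
\end{gathered}
\end{equation}

\section{The Gauss--Bonnet inequality}\label{S3}

We shall apply the estimates of this section and the next to a perturbation of $G$, so we work in the following setting. We are given a finite family $\cT$ of cubes, and we write $\zeta=\zeta_\cT$. The function $\Phi$ is positive and of class $W^{2,4}$ near the cubes of $\cT_2$. On each cube $W\in\cT_2$ it satisfies
\begin{equation}\label{3.1}
\delta|\nabla\Phi|\le C\Phi,\qquad\fint_W\delta^2|\nabla^2\Phi|\le C\Phi(X_W),\qquad L\Phi=\rho\,|\nabla\Phi|\,\delta^{-2},
\end{equation}
where $\rho$ is a bounded function. Finally, $V\ge0$ is a supersolution in $\Omega$ such that $V^2\ge\Phi$ on $\supp\zeta$. All boundary terms will be controlled by
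\[
\cB=\sum_{W\in\partial\cT}\Phi(X_W)+\sum_{W\in\cT_2\sm\cT_1}\inf_WV^2.
\]
Notice that $\nabla\zeta$ is supported on the cubes within distance $1$ of $\partial\cT$.

Set $m=|\nabla\Phi|$, $\theta=\delta m/\Phi$, and $d\mu=m\,\delta^{-2}dX$. Where $m>0$, set
\[
\nu=\frac{\nabla\Phi}m,\qquad\tau=\nu\cdot N,\qquad g=\frac{\delta\nabla m}m,\qquad q=-\nu\cdot g.
\]
The equation in \eqref{3.1} becomes $\Delta\Phi=(\tau+\rho)m/\delta$. In the model case where $\Gamma$ is a line and $\Phi=\delta$, we have $\theta=\tau=1$ and $g=0$.

\begin{pro}\label{GB}
We have $\int\zeta\,\big(|g|^2+(\tau+\rho)q\big)\,d\mu\le C\cB$. In particular, $\int\zeta|g|^2d\mu$ is finite.
\end{pro}

\begin{proof}
The integral is $\int\zeta\cD\,dX$, where $\cD=(|\nabla m|^2-\Delta\Phi\,\partial_\nu m)/m$ on $\{m>0\}$ and $\cD=0$ elsewhere.

Choose a smooth open set $U$ that contains the cubes of $\cT_1$ and is relatively compact in the interior of the union of the cubes of $\cT_2$. In $U$ we have $\Delta\Phi={\bf v}\cdot\nabla\Phi$, with $\bf v$ bounded. Let ${\bf v}_j$ be smooth and tend to $\bf v$ boundedly almost everywhere. Solve $\Delta\Phi_j={\bf v}_j\cdot\nabla\Phi_j$ in $U$, with $\Phi_j=\Phi$ on $\partial U$. Then $\Phi_j$ is smooth and positive in $U$, and $\Phi_j\to\Phi$ in $W^{2,4}(U)$ \cite[Theorems 9.1, 9.13, 9.15]{GT}. We first prove an inequality for $\Phi_j$. To lighten the notation, $m$, $\nu$, $\cD$, and $\bf v$ refer to $\Phi_j$ until \eqref{3.5}.

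On $\{m>0\}$, let $H=\dv\nu$ and $K$ be the mean and Gauss curvatures of the level surfaces. Then
\[
\dv(H\nu-\partial_\nu\nu)=H^2-\sum_{i,k}\partial_i\nu_k\,\partial_k\nu_i=2K.
\]
Since $mH=\Delta\Phi_j-\partial_\nu m$ and $m\,\partial_\nu\nu=\nabla m-(\partial_\nu m)\nu$, the field $\cY=m(H\nu-\partial_\nu\nu)$ equals $\Delta\Phi_j\,\nu-\nabla m$. Therefore $\cY\cdot\nabla m=-m\cD$ and $\dv\cY=2Km-\cD$. Also, because $K\le H^2/4$,
\begin{equation}\label{3.2}
\cD\ge\frac78\frac{|\nabla m|^2}m-2|{\bf v}|^2m\qquad\text{and}\qquad2Km\le\frac34\frac{|\nabla m|^2}m+\frac32|{\bf v}|^2m.
\end{equation}

Let $\chi$ be smooth and nondecreasing, with $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$. For $s>0$ we integrate $\dv(\zeta\chi(m/s)\cY)$ and get
\[
\int\zeta\Big(\chi\big(\tfrac ms\big)+\tfrac ms\chi'\big(\tfrac ms\big)\Big)\cD=2\int\zeta\chi\big(\tfrac ms\big)Km+\int\chi\big(\tfrac ms\big)\cY\cdot\nabla\zeta.
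\]
By \eqref{3.2}, the term with $\chi'$ is bounded from below by a quantity that tends to $0$ with $s$. Then \eqref{3.2} shows that $\zeta|\nabla m|^2/m$, and hence $\zeta K_+m$, is integrable on $\{m>0\}$. We may now let $s\to0$ by monotone convergence, and we obtain
\begin{equation}\label{3.3}
\int\zeta\cD\le2\int_{\{m>0\}}\zeta Km+C\int|\nabla^2\Phi_j||\nabla\zeta|.
\end{equation}

By Sard's theorem, for almost every $(t,\lambda)\in(0,\infty)\times(0,1)$, the set $\Sigma_{t,\lambda}=\{\Phi_j=t,\ \zeta\ge\lambda\}$ is a smooth compact surface with boundary. Let $n(t)$ be the number of compact components of $\{\Phi_j=t\}$ contained in $\supp\zeta$. A closed component of $\Sigma_{t,\lambda}$ has Euler characteristic at most $2$. Any other component has Euler characteristic at most $1$ and has at least one boundary curve. By Fenchel's theorem, every closed space curve has total curvature at least $2\pi$. So the Gauss--Bonnet theorem gives
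\[
\int_{\Sigma_{t,\lambda}}K\le4\pi n(t)+2\int_{\partial\Sigma_{t,\lambda}}\kappa,
\]
where $\kappa\ge0$ is the curvature of the boundary curves in $\R^3$. These curves are tangent to $J=\nabla\Phi_j\times\nabla\zeta$, so $\kappa\le|\nabla J|/|J|$. Moreover, $|J|$ is the Jacobian of the map $(\Phi_j,\zeta)$. We integrate in $t$ and $\lambda$ and use the coarea formula on both sides:
\begin{equation}\label{3.4}
\int_{\{m>0\}}\zeta Km\le4\pi\int_0^\infty n(t)\,dt+C\int\big(|\nabla^2\Phi_j||\nabla\zeta|+m|\nabla^2\zeta|\big).
\end{equation}

It remains to bound $n(t)$ for a regular value $t$. The complement in $\R^3$ of the $n(t)$ closed surfaces has $n(t)$ bounded components. Let $R$ be one of them. Its boundary does not meet $\Gamma$, so \eqref{1.2} implies that $\overline R\subset\Omega$. We cannot have $R\subset U$, because the maximum principle would then give $\Phi_j=t$ on $R$. On the other hand, $\partial R\subset\supp\zeta$, which lies in the interior of the union of the cubes of $\cT_1$. Being connected, $R$ therefore meets a cube $W\in\cT_2\sm\cT_1$. This cube does not meet $\supp\zeta$, so $W\subset R$.

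On $\partial R$ we have $V^2\ge t-\|\Phi_j-\Phi\|_\infty$. Since $V$ is a supersolution, the same bound holds in $R$, and in particular on $W$. Different components $R$ give different cubes. Hence
\begin{equation}\label{3.5}
\int_0^\infty n(t)\,dt\le\sum_{W\in\cT_2\sm\cT_1}\big(\inf_WV^2+\|\Phi_j-\Phi\|_\infty\big).
\end{equation}
We combine \eqref{3.3}--\eqref{3.5} and let $j\to\infty$. Fatou's lemma applies on the left, by \eqref{3.2}. The limit of the right-hand side is at most $C\cB$, by \eqref{3.1}.
\end{proof}

\section{A logarithmic estimate}\label{S4}

We keep the setting of Section \ref{S3}. When $\Phi=G$, the integral $\int\zeta q\,d\mu$ measures the average increase of $\log|\nabla G|$ as one follows the gradient lines towards $\Gamma$. This is the quantity that we want to bound. Proposition \ref{GB} bounds the integral of $|g|^2+\tau q$ instead, and the factor $\tau$ is the obstacle. We remove it with the following two functions.

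For $\theta\ge0$ and $-1\le\tau\le1$, set $y=1-\tau$ and $\theta_0=6/(6-y)\in[1,3/2]$, and define
\[
a(\theta,\tau)=\begin{cases}\frac13y\theta-2\log\theta_0&\text{if }\theta\le\theta_0,\\[2pt] 2(\theta-1-\log\theta)&\text{if }\theta\ge\theta_0,\end{cases}\qquad b(\theta)=\tfrac34(1-\theta)_+^2.
\]
Both functions are $C^1$, and $\partial_\tau a=\frac13(\theta_0-\theta)_+\ge0$. Set
\[
U_1=\theta\,\partial_\theta a+\tau b',\qquad U_2=\partial_\tau a+b'.
\]
The formulas show that $|a|+|U_1|+|U_2|\le C(|\theta-1|+y)$.

\begin{lem}\label{alg}
For all $\theta\ge0$ and $\tau\in[-1,1]$,
\[
M:=U_1(\theta-\tau)-\tfrac14(U_1-y)^2-(1-\tau^2)\big(U_2+\tfrac14U_2^2\big)-\tau b\ \ge\ \tfrac1{12}\big((\theta-1)^2+y^2\big).
\]
\end{lem}

\begin{proof}
First suppose that $\theta\ge\theta_0$, and write $x=\theta-1\ge y/6$. Then $U_1=2x$ and $U_2=b=0$, so $M=x^2+3xy-y^2/4\ge x^2+y^2/4$.

For the other cases, set $u_0=\frac13(\theta_0-1)=\frac y{3(6-y)}\le\frac16$. Since $1-\tau^2=y(2-y)$,
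\begin{equation}\label{4.1}
(1-\tau^2)\big(u_0+\tfrac14u_0^2\big)\le\tfrac{25}{24}\cdot\tfrac19y^2\le\tfrac18y^2.
\end{equation}
If $1\le\theta\le\theta_0$, then $U_1=y\theta/3\in[y/3,y/2]$, $0\le U_2\le u_0$, and $b=0$. So $M\ge(\frac13-\frac19-\frac18)y^2=\frac7{72}y^2$. This is enough, because $\theta-1\le y/4$.

Finally, suppose that $z=1-\theta\in(0,1]$. Then
\[
U_1=\tfrac y3-\big(\tfrac32-\tfrac76y\big)z,\qquad U_2=u_0-\tfrac76z,\qquad\theta-\tau=y-z.
\]
We expand $M$ in powers of $z$ and find
\begin{multline*}
M=\Big[\tfrac29y^2-(1-\tau^2)\big(u_0+\tfrac14u_0^2\big)\Big]\\+\Big[\tfrac7{18}y^2+\tfrac7{12}(1-\tau^2)u_0\Big]z+\Big[\tfrac3{16}-\tfrac29y\Big]z^2.
\end{multline*}
By \eqref{4.1} and because $z\ge z^2$,
\[
M\ge\tfrac7{72}y^2+\big(\tfrac7{18}y^2-\tfrac29y+\tfrac3{16}\big)z^2.
\]
The minimum of the last parenthesis is $\frac3{16}-\frac2{63}>\frac17$.
\end{proof}

The square function that we gain is built from the numbers
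\[
\beta_W(\Phi)^2=\fint_{W^*}\Big|\log\frac\Phi\delta-\fint_{W^*}\log\frac\Phi\delta\Big|^2+\fint_{W^*}\Big(\frac{\delta|\nabla\Phi|}\Phi-1\Big)^2.
\]
They are bounded for $W\in\cT$, by \eqref{3.1}.

\begin{pro}\label{log}
In the setting of Section \ref{S3},
\[
-\int\zeta\,\delta^{-1}\nabla\Phi\cdot\nabla\log\frac\Phi\delta+c\sum_{W\in\cT}\Phi(X_W)\beta_W(\Phi)^2\le C\int\zeta\rho^2d\mu+C\cB.
\]
\end{pro}

\begin{proof}
We now evaluate $a$, $b$, $U_1$, $U_2$ at $(\theta(X),\tau(X))$. Let $N_T=N-\tau\nu$ and $g_T=g+q\nu$ be the components of $N$ and $g$ orthogonal to $\nu$. On $\{m>0\}$,
\begin{equation}\label{4.2}
\delta\nabla\theta=\theta\,(N-\theta\nu+g)\qquad\text{and}\qquad\delta\,\partial_\nu\nu=g_T.
\end{equation}
Consider the vector field
\[
\Xi=a\,\delta^{-1}\nabla\Phi+b\,\Phi\,\delta^{-2}N.
\]
We claim that $\dv\Xi\le(T+a\rho)\,\mu$ as distributions near $\supp\zeta$, where
\[
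T=U_1(\tau-\theta-q)+U_2\,(1-\tau^2+N_T\cdot g)+\tau b.
\]
Indeed, \eqref{2.1} and \eqref{4.2} give $\delta\,\partial_\nu\tau\le N_T\cdot g+1-\tau^2$. Since $\partial_\tau a\ge0$,
\[
\dv(a\delta^{-1}\nabla\Phi)\le\big[a\rho+\theta\,\partial_\theta a\,(\tau-\theta-q)+\partial_\tau a\,(1-\tau^2+N_T\cdot g)\big]\mu.
\]
To justify this computation, replace $N$ by a mollification in the definition of $\tau$. The field $a\delta^{-1}\nabla\Phi$ is then a locally Lipschitz function of $X$ and $\nabla\Phi$. It belongs to $W^{1,4}$, its derivative vanishes almost everywhere on $\{m=0\}$, and the chain rule holds on $\{m>0\}$. We use the mollified version of \eqref{2.1} and pass to the limit by dominated convergence. Next, since $b\ge0$, \eqref{2.1} and \eqref{4.2} give
\[
\dv(b\,\Phi\,\delta^{-2}N)\le\delta^{-2}N\cdot\nabla(b\Phi)=\big[\tau b+b'\,(1-\theta\tau-\tau q+N_T\cdot g)\big]\mu.
\]
The claim follows, because $1-\theta\tau=\tau(\tau-\theta)+1-\tau^2$.

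As $|\Xi|\le C\Phi\delta^{-2}$, we deduce that $-\int\zeta(T+a\rho)\,d\mu\le C\cB$. We add this to Proposition \ref{GB}:
\begin{equation}\label{4.3}
\int\zeta\,(|g|^2+\tau q-T)\,d\mu\le\int\zeta\rho\,(a-q)\,d\mu+C\cB.
\end{equation}
Set $\Lambda=|g|^2+(\theta-1)^2+y^2$. Since $|g|^2=q^2+|g_T|^2$ and $|N_T|^2=1-\tau^2$, completing the squares gives
\[
|g|^2+\tau q-T=q+\big(q+\tfrac12(U_1-y)\big)^2+\big|g_T-\tfrac12U_2N_T\big|^2+M\ \ge\ q+c\Lambda,
\]
by Lemma \ref{alg} and the bounds on $U_1$ and $U_2$. Also $|a-q|\le C\Lambda^{1/2}$. So \eqref{4.3} yields
\begin{equation}\label{4.4}
\int\zeta q\,d\mu+c\int\zeta\Lambda\,d\mu\le C\int\zeta\rho^2d\mu+C\cB.
\end{equation}

The measure $d\mu=\theta\,\Phi\delta^{-3}dX$ degenerates where $\theta$ is small, and we handle this region with Lemma \ref{Hardy}. Apply the first inequality in \eqref{2.2} to $\zeta\Phi(\frac12-\theta)_+$. Since $\Phi|\nabla\theta|\le m(2+|g|)$ where $\theta<\frac12$, we get
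\[
\int_{\{\theta<1/4\}}\zeta\,\Phi\,\delta^{-3}\le C\int_{\{\theta<1/2\}}\zeta\,(1+|g|)\,d\mu+C\cB\le C\int\zeta\Lambda\,d\mu+C\cB.
\]
Hence
\begin{equation}\label{4.5}
\int\zeta\,(\theta-1)^2\Phi\,\delta^{-3}\le C\int\zeta\Lambda\,d\mu+C\cB.
\end{equation}

On $W^*$, the function $\Phi/\delta$ is comparable to a constant, and it differs from $m$ by $|\theta-1|\Phi/\delta$. So Poincar\'e's inequality for $m$ gives
\[
\Phi(X_W)\beta_W(\Phi)^2\le C\int_{W^*}(\theta-1)^2\Phi\,\delta^{-3}+C\int_{W^*}|g|^2d\mu.
\]
We have $\zeta=1$ on $W^*$ for all $W\in\cT$ that are not within distance $1$ of $\partial\cT$. Therefore
\begin{equation}\label{4.6}
\sum_{W\in\cT}\Phi(X_W)\beta_W(\Phi)^2\le C\int\zeta\Lambda\,d\mu+C\cB.
\end{equation}

Finally, the first term in the statement is $\int\zeta(\tau-\theta)\,d\mu$. By \eqref{4.2} and an integration by parts,
\begin{multline*}
\int\zeta\,(\tau-\theta-q)\,d\mu=\int\zeta\,\delta^{-1}\nabla\Phi\cdot\nabla\log\theta\\=-\int\zeta\rho\log\theta\,d\mu-\int\log\theta\;\delta^{-1}\nabla\Phi\cdot\nabla\zeta.
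\end{multline*}
(Use $\log(\theta+s)$ and let $s\to0$.) The last integral is at most $C\cB$ in absolute value. Since $\theta\log^2\theta\le(\theta-1)^2$, \eqref{4.5} bounds the previous one by a small multiple of $\int\zeta\Lambda\,d\mu$, plus $C\int\zeta\rho^2d\mu+C\cB$. We conclude with \eqref{4.4} and \eqref{4.6}.
\end{proof}

\section{From the logarithm to a power}\label{S5}

We return to the Green function. All the cubes in this section lie in $\{\delta<1/2\}$, where \eqref{2.8} holds. Set
\[
\beta_W=\beta_W(G),\qquad\theta_G=\frac{\delta|\nabla G|}G,\qquad h=\sum_W\varphi_W\fint_{W^*}\log\frac G\delta.
\]
Let $\wt\beta_W\le C$ be the maximum of $\beta_{W'}$ over the cubes $W'$ within distance $2$ of $W$. On $W$ we have $e^h\approx G/\delta$, and
\begin{equation}\label{5.1}
\delta|\nabla h|+\delta^2|\nabla^2h|\le C\wt\beta_W,\qquad\fint_W\Big|\log\frac G\delta-h\Big|^2\le C\wt\beta_W^2.
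\end{equation}
For a small $\ep>0$, we introduce the weights and the linear functional
\[
p_W=G_W\Big(\frac{G_W}{\ell(W)}\Big)^\ep,\qquad I(Z)=-\int Z\,e^{\ep h}\,\delta^{-1}\nabla G\cdot\nabla h.
\]
Neighbors have comparable weights, and $W$ contributes at most $Cp_W\sup_W|Z|$ to $I(Z)$. It will be important that the constants below do not depend on $\ep$.

\begin{pro}\label{power}
If $\ep$ is smaller than an absolute constant, then for every finite family $\cS$ of cubes contained in $\{\delta<1/4\}$,
\[
I(\zeta_\cS)+c\sum_{W\in\cS}p_W\beta_W^2\le C\sum_{W\in\partial\cS}p_W.
\]
\end{pro}

We would like to apply Proposition \ref{log} to $Ge^{\ep h}$. But this function may have small local extrema near the critical points of $G$, and then it does not satisfy \eqref{3.1}. So we shall first make the factor $e^{\ep h}$ locally constant near most of these points.

\begin{proof}
Set $Q=\sum_{W\in\cS}p_W\beta_W^2$, $P=\sum_{W\in\partial\cS}p_W$, and $\sigma=\sqrt\ep$. Every cube of $\cS_6\sm\cS$ is within distance $6$ of $\partial\cS$, so
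\begin{equation}\label{5.2}
\sum_{W\in\cS_3}p_W\wt\beta_W^2\le C(Q+P).
\end{equation}
Call $W$ \emph{critical} if $\min_W\theta_G\le1/2$. By the H\"older estimate in \eqref{2.8}, $\beta_W\ge c$ for every critical cube.

\ms\noindent\emph{Step 1. The function $\Phi$.}
Choose a smooth function $S$ on $\R$, of period $1/\sigma$, such that $S'=-\ep$ outside $[0,1]+\sigma^{-1}\mathbb Z$ and $|S|+|S'|+|S''|\le C\sigma$. This is possible because $S$ only has to recover $\ep/\sigma=\sigma$ on $[0,1]$. Let $\chi$ be the sum of the $\varphi_W$ over the critical cubes and their neighbors. For a number $t_0$ to be chosen, define
\[
\Phi=G\phi,\qquad\log\phi=\ep h+\chi\,S(h+t_0).
\]
If $\chi$ does not vanish on $W$, then $\wt\beta_W\ge c$. Together with \eqref{5.1}, this shows that on every cube $W$,
\begin{equation}\label{5.3}
|\log\phi-\ep h|+\delta|\nabla\log\phi|+\delta^2|\nabla^2\log\phi|\le C\sigma\wt\beta_W.
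\end{equation}
In particular $\Phi\approx p_W$ on $W$.

Call a critical cube $W$ \emph{exceptional} if $h(W)+t_0$ meets $[0,1]+\sigma^{-1}\mathbb Z$. Since $\osc_Wh\le C$, this happens for a proportion at most $C\sigma$ of the values $t_0\in[0,1/\sigma]$. By \eqref{5.2}, we can choose $t_0$ so that the exceptional cubes of $\cS_2$ have total weight at most $C\sigma(Q+P)$.

Let $\cT$ be the family of cubes of $\cS$ at distance at least $3$ from every exceptional cube. Each cube of $\cS\sm\cT$ or of $\partial\cT$ either lies in $\partial\cS$ or is within distance $3$ of an exceptional cube of $\cS_2$. So
\begin{equation}\label{5.4}
\sum_{W\in(\cS\sm\cT)\cup\partial\cT}p_W\le C(\sigma Q+P).
\end{equation}

We check \eqref{3.1} on a cube $W\in\cT_2$. The first two estimates follow from \eqref{2.8} and \eqref{5.3}. If $W$ is critical, then it is not exceptional, so $\phi$ is constant on $W$ and $L\Phi=0$ there. If $W$ is not critical, then $\delta|\nabla\Phi|\ge\Phi/4$ on $W$, while
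\[
|L\Phi|=|2\delta^{-1}\nabla G\cdot\nabla\phi+G\,L\phi|\le C\sigma\wt\beta_W\Phi\,\delta^{-3}.
\]
In both cases the equation in \eqref{3.1} holds, with
\begin{equation}\label{5.5}
|\rho|\le C\sigma\wt\beta_W\quad\text{on }W.
\end{equation}

\noindent\emph{Step 2. The supersolution $V$.}
Let $v_0=G^{1/2}e^{\ep h/2}$. Since $LG^{1/2}=-\frac14\theta_G^2G^{1/2}\delta^{-3}$, \eqref{5.1} gives
\[
Lv_0\le\big(C\ep-\tfrac14\theta_G^2\big)v_0\,\delta^{-3}.
\]
Set $v=\zeta_{\cS_2}v_0$ and $F=(Lv)_+$. On the critical cubes of $\cS$ we have $F\le C\ep p_W^{1/2}\delta^{-3}$. On the cubes of $\cS_3\sm\cS$ we have $F\le Cp_W^{1/2}\delta^{-3}$. Elsewhere $F=0$.

By \eqref{2.2} and the Lax--Milgram theorem, there is a function $\xi\ge0$ such that $-L\xi=F$ in $\Omega$ and
\[
\int\xi^2\delta^{-3}\le C\int F^2\delta^3\le C(\ep^2Q+P).
\]
It is continuous because $F$ is bounded. Then $V=2(v+\xi)$ is a supersolution in $\Omega$, and $V^2\ge\Phi$ on the cubes of $\cS_1$. Moreover, $\inf_WV^2\le Cp_W+C\int_W\xi^2\delta^{-3}$. The cubes of $\cT_2\sm\cT_1$ are within distance $2$ of $\partial\cT$, so \eqref{5.4} gives $\cB\le C(\sigma Q+P)$.

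\ms\noindent\emph{Step 3. Conclusion.}
We apply Proposition \ref{log}, with $\zeta=\zeta_\cT$. By \eqref{5.5} and \eqref{5.2}, its right-hand side is at most $C(\sigma Q+P)$. Since $\beta_W\le\beta_W(\Phi)+C\sup_{W^*}\delta|\nabla\log\phi|$, we deduce from \eqref{5.2}--\eqref{5.4} that
\begin{equation}\label{5.6}
-\int\zeta\,\delta^{-1}\nabla\Phi\cdot\nabla\log\frac\Phi\delta+cQ\le C(\sigma Q+P).
\end{equation}
Write $\log(\Phi/\delta)=(1+\ep)h+h_1$. By \eqref{5.1} and \eqref{5.3}, $h_1$ is bounded and $\fint_Wh_1^2\le C\wt\beta_W^2$. An integration by parts and \eqref{5.5} give
\[
\Big|\int\zeta\,\delta^{-1}\nabla\Phi\cdot\nabla h_1\Big|\le\int\zeta\,|\rho h_1|\,d\mu+C\cB\le C(\sigma Q+P).
\]
Next, $|\nabla\Phi-e^{\ep h}\nabla G|\le C\sigma\wt\beta_W\Phi/\delta$ and $|\nabla h|\le C\wt\beta_W/\delta$ on $W$. So $-\int\zeta\delta^{-1}\nabla\Phi\cdot\nabla h$ differs from $I(\zeta_\cT)$ by at most $C\sigma(Q+P)$. By \eqref{5.4}, $|I(\zeta_\cS)-I(\zeta_\cT)|\le C(\sigma Q+P)$. Thus \eqref{5.6} becomes
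\[
(1+\ep)I(\zeta_\cS)+cQ\le C(\sigma Q+P),
\]
and we absorb $C\sigma Q$ when $\ep$ is small.
\end{proof}

We now pass to smooth cutoffs that reach the boundary. For a locally Lipschitz function $Z$ on $\Omega$, set $\cE(Z)=\sum_Wp_W\,\ell(W)\sup_W|\nabla Z|$.

\begin{cor}\label{smooth}
If $\ep$ is smaller than an absolute constant, then for every nonnegative $f\in C_c^\infty(\R^3)$ supported in $\{\delta<1/5\}$,
\[
\frac1\ep\int e^{\ep h}\delta^{-1}\nabla G\cdot\nabla f+c\sum_Wf(X_W)\,p_W\beta_W^2\le C\cE(f)<\infty.
\]
\end{cor}

\begin{proof}
Take $\ep\le\eta$. By \eqref{2.5} and \eqref{2.6}, the cubes of side length $\ell$ in $\{\delta<1/2\}$ satisfy $\sum p_W\le C\ell^{-\ep}$ and $\sum G_Wp_W\le C\ell^{\eta(1+\ep)-\ep}$. So $\cE(f)$ is finite, and so is the sum of the $G_Wp_W$.

Let $s>0$, $\Psi(t)=t/(t+s)$, and $Z=f\,\Psi(G)$. Then $\sum_Wp_W\sup_WZ<\infty$, which justifies the limits and the integrations by parts below. Apply Proposition \ref{power} to the finite families $\{W:Z(X_W)>\lambda\}$ and integrate in $\lambda>0$. This gives
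\[
I\Big(\sum_WZ(X_W)\varphi_W\Big)+c\sum_WZ(X_W)\,p_W\beta_W^2\le C\cE(Z).
\]
The first term differs from $I(Z)$ by at most $C\cE(Z)$. Set $u=fe^{\ep h}G^2\Psi'(G)$. Since $LG=0$ away from $X_0$,
\[
\ep I(Z)=\int e^{\ep h}\delta^{-1}\nabla G\cdot\nabla Z=\int\Psi(G)\,e^{\ep h}\delta^{-1}\nabla G\cdot\nabla f+\int u\,\theta_G^2\,\delta^{-3}.
\]
On the other hand, $\cE(Z)\le C\cE(f)+C\int u\,\delta^{-3}$. The first inequality in \eqref{2.2} extends to $u$ by exhaustion, and gives
\[
\int u\,\delta^{-3}\le C\int u\,(\ep+\theta_G)\,\delta^{-3}+C\cE(f).
\]
For small $\ep$, it follows that $\int u\,\delta^{-3}\le C\int u\,\theta_G^2\,\delta^{-3}+C\cE(f)$. Because of the factor $1/\ep$ in $I(Z)$, the terms with $u$ are absorbed. We let $s\to0$ and obtain the result.
\end{proof}

\section{Proofs of the main results}\label{S6}

The following local estimate is used for both Theorem \ref{T1} and Theorem \ref{T3}. Set $A=4A_0+1$.

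\begin{pro}\label{max}
There is an absolute constant $\ep>0$, admissible in Corollary \ref{smooth}, with the following property. Let $B=B(x,r)$, with $x\in\Gamma$ and $r\le1/20$. For $\lambda>0$, let $E_\lambda$ be the set of $y\in\Gamma\cap B$ such that $\omega(B(y,t))>\lambda t$ for some $t<r$. Then
\[
\omega(E_\lambda)\le C\Big(\frac{\omega(AB)}{\lambda r}\Big)^\ep\omega(AB).
\]
\end{pro}

\begin{proof}
We may assume that $\omega(AB)\le\lambda r$. For each $y\in E_\lambda$, choose $r_y<r$ such that $\omega(B(y,r_y))>\lambda r_y$, and such that $r_y$ is more than half the supremum of these radii. Then
\begin{equation}\label{6.1}
\omega(B(y,t))\le\lambda t\quad\text{for }2r_y\le t\le4A_0r.
\end{equation}
By Vitali's lemma, we can select balls $B_j=B(y_j,r_j)$, $j\ge1$, among the $B(y,r_y)$ so that the $2B_j$ are disjoint and the $10B_j$ cover $E_\lambda$. Then $\omega(E_\lambda)\le10\lambda\sum r_j$. To estimate this sum, we may assume that it is finite and has finitely many terms.

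Let $f_0$ and $f_j$ be standard cutoffs with ${\bf1}_{3B}\le f_0\le{\bf1}_{4B}$ and ${\bf1}_{B_j}\le f_j\le{\bf1}_{2B_j}$. We shall apply Corollary \ref{smooth} to $f=f_0-\sum_{j\ge1}f_j\ge0$. By \eqref{2.6}, after a summation over the side lengths,
\begin{equation}\label{6.2}
\Big|\int e^{\ep h}\delta^{-1}\nabla G\cdot\nabla f_0\Big|\le C\cE(f_0)\le C\omega(AB)^{1+\ep}r^{-\ep}.
\end{equation}

Now fix $j\ge1$, and set $s_W=G_W/(\lambda\ell(W))$. Consider the cubes of side length $\ell=tr_j$ that meet $2B_j$. There are at most $Ct^{-3}$ of them, and $\sum G_W\le C\lambda r_j$ by \eqref{2.6} and \eqref{6.1}. So $s_W\le C/t$. Also, by H\"older's inequality,
\[
\sum G_Ws_W^{-1/4}\le\Big(\sum G_W\Big)^{3/4}(Ct^{-3}\lambda\ell)^{1/4}\le C\lambda r_j\,t^{-1/2}.
\]
We multiply by $t$ and sum over the side lengths:
\begin{equation}\label{6.3}
\sum_{W\cap2B_j\ne\emptyset}G_W\big(s_W^{1/4}+s_W^{-1/4}\big)\frac{\ell(W)}{r_j}\le C\lambda r_j.
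\end{equation}
For $\ep\le1/8$, we have on $W$
\[
p_W\le C\lambda^\ep G_W\big(s_W^{1/4}+s_W^{-1/4}\big),\qquad|e^{\ep h}-\lambda^\ep|\le C\ep\lambda^\ep\big(s_W^{1/4}+s_W^{-1/4}\big).
\]
So \eqref{6.3} gives $\cE(f_j)\le C\lambda^{1+\ep}r_j$. Together with \eqref{2.7}, it also gives
\[
-\int e^{\ep h}\delta^{-1}\nabla G\cdot\nabla f_j\ge\lambda^\ep\int f_j\,d\omega-C\ep\lambda^{1+\ep}r_j\ge(1-C\ep)\lambda^{1+\ep}r_j.
\]
Corollary \ref{smooth} and \eqref{6.2} now yield
\[
\Big(\frac1\ep-C\Big)\lambda^{1+\ep}\sum_{j\ge1}r_j\le\frac C\ep\,\omega(AB)^{1+\ep}r^{-\ep}.
\]
We fix $\ep$ so small that $C\ep\le1/2$, and the proposition follows.
\end{proof}

From now on $\ep$ is fixed, and $\alpha=\ep/2$.

\begin{proof}[Proof of Theorem \ref{T1}]
Let $\omega^*(y)=\sup_{t>0}\omega(B(y,t))/t$. Cover $\Gamma$ by balls $B$ of radius $1/20$, centered on $\Gamma$, such that the $AB$ have bounded overlap. Since $\omega$ is a probability measure, Proposition \ref{max} gives
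\begin{equation}\label{6.4}
\omega(\{\omega^*>\lambda\})\le C\lambda^{-\ep}\quad\text{for }\lambda\ge20,
\end{equation}
and the same bound is trivial for smaller $\lambda$. A Borel set $U$ that meets $\{\omega^*\le\lambda\}$ satisfies $\omega(U)\le\lambda\diam U$. Hence $\omega(E)\le C\lambda^{-\ep}+\lambda\H^1_\infty(E)$. Optimizing in $\lambda$, we get $\omega(E)\le C\H^1_\infty(E)^{\ep/(1+\ep)}$. This implies the theorem, because $\omega(E)\le1$ and $\delta(X_0)=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Let $\Theta^*(x)$ and $\Theta_*(x)$ be the upper and lower limits of $\omega(B(x,r))/r$ as $r\to0$. By \eqref{6.4}, $\Theta^*<\infty$ $\omega$-almost everywhere. Sets of finite length contained in $\{\Theta^*=0\}$ are $\omega$-null \cite[Theorem 6.9]{Mat}. So it is enough to show that the restriction of $\omega$ to $F=\{\Theta^*>0\}$ is rectifiable. We use the Marstrand--Mattila criterion \cite[Theorem 16.7]{Mat}: a measure is rectifiable if, at almost every point, its lower and upper densities are positive and finite and all its tangent measures are multiples of the length on a line.

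We start with the lower density. Let $\lambda>0$, and suppose that $x$ is an $\omega$-density point of $F_\lambda=\{\Theta^*>\lambda,\ \Theta_*=0\}$, with $x\in F_\lambda$. Let $s<\lambda/A$ be small, and choose $r_0<s$ such that $\omega(B(x,r_0))<sr_0$. The ratio $\omega(B(x,r))/r$ cannot be nonincreasing along the whole sequence $r=A^{-i}r_0$, since then $\Theta^*(x)\le As$. Let $r$ be the first term at which it increases, and set $B=B(x,r)$. Then $\omega(AB)\le A\omega(B)$ and $\omega(AB)\le Asr$. Proposition \ref{max} gives $\omega(F_\lambda\cap B)\le C(s/\lambda)^\ep\omega(B)$, which is impossible for small $s$. So $\Theta_*>0$ $\omega$-almost everywhere on $F$.

We turn to the tangent measures. By Corollary \ref{smooth}, $\sum p_W\beta_W^2<\infty$, where the sum is over the cubes contained in any fixed bounded part of $\{\delta<1/10\}$. Given $s>0$, call $W$ \emph{bad} if $\beta_W\ge s$ and $G_W\ge s\ell(W)$. The bad cubes in that sum satisfy $\sum\ell(W)<\infty$. So the set of points that lie within distance $\ell(W)/s$ of arbitrarily small bad cubes $W$ has zero length. By Theorem \ref{T1}, it is $\omega$-null.

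Let $x$ lie outside these sets for all rational $s$, and assume that $0<\Theta_*(x)\le\Theta^*(x)<\infty$. Let $r_k\to0$, and consider
\[
\delta_k=\frac{\delta(x+r_k\,\cdot)}{r_k},\qquad g_k=\frac{G(x+r_k\,\cdot)}{r_k},\qquad\omega_k=\frac{\omega(x+r_k\,\cdot)}{r_k}.
\]
By \eqref{2.5} and \eqref{2.8}, along a subsequence, $\delta_k\to\delta_\infty$ locally uniformly, $\omega_k\to\omega_\infty\ne0$ weakly, and $g_k\to g_\infty$ in $C^1_{loc}(\{\delta_\infty>0\})$. The function $g_\infty$ solves $\dv\delta_\infty^{-1}\nabla g_\infty=0$. The identity \eqref{2.7} passes to the limit, because by \eqref{2.6} the region $\{\delta_k<t\}$ contributes $O(t)$ to it, uniformly in $k$. In particular, $g_\infty>0$ on some component $\Omega'$ of $\{\delta_\infty>0\}$.

By our choice of $x$, the numbers $\beta_W$ tend to $0$ for the cubes whose rescalings meet a given compact subset of $\Omega'$. So $g_\infty/\delta_\infty$ is constant on $\Omega'$, by \eqref{5.1}. Then $u=\delta_\infty^2/2$ satisfies $\Delta u=2$ and $|\nabla u|^2=2u$ on $\Omega'$. Taking the Laplacian of the second equation gives $|\nabla^2u|^2=2$, and taking it again gives $\nabla^3u=0$. Thus $u=\frac12|\nabla u|^2$ is a quadratic polynomial whose Hessian is a projection of rank $2$. This means that $\delta_\infty$ is the distance to a line on $\Omega'$. Since $\delta_\infty$ vanishes on $\partial\Omega'$, the set $\Omega'$ is the whole complement of this line. By \eqref{2.7}, $\omega_\infty$ is a multiple of the length on the line. As $\omega$ and $\omega_{\vert F}$ have the same densities and tangent measures at $\omega$-almost every point of $F$, the criterion applies.
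\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Theorem \ref{T1} gives $\omega\ll\H^1_{\vert\Gamma}$. By \eqref{1.2}, $\H^1(\Gamma\cap B(y,t))\ge t$ for $y\in\Gamma$, so the density is at most $\omega^*$. The $L^{1+\alpha}$ bound then follows from \eqref{6.4}.

For the reverse absolute continuity we use two published results. Let $\Sigma$ be the graph of a Lipschitz function from $\R$ to $\R^2$ with a small enough constant, and let $\delta_\Sigma$ be the distance to $\Sigma$. First, the harmonic measure for $\dv\delta_\Sigma^{-1}\nabla$ is $A_\infty$ with respect to $\H^1_{\vert\Sigma}$ \cite{DFM1}, \cite{DFM3}. Second, by the perturbation theorem of Mayboroda and Poggi \cite{MP}, the same is true for $\dv\wt w\nabla$, provided that $\wt w\approx\delta_\Sigma^{-1}$ and that $\mathfrak a^2\delta_\Sigma^{-2}dX$ is a Carleson measure, where
\[
\mathfrak a(X)=\sup_{B(X,\delta_\Sigma(X)/2)}|\wt w\,\delta_\Sigma-1|.
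\]

Suppose that $E\subset\Gamma$ satisfies $\H^1(E)>0$ and $\omega(E)=0$. Since $\Gamma$ has locally finite length, $\Omega$ is connected, and so $\omega^X(E)=0$ for all $X$. Each bounded part of $\Gamma$ is covered by finitely many continua of finite length, so $\Gamma$ is rectifiable. We may therefore assume that $E$ is compact and contained in a graph $\Sigma$ as above. For $x\in E$, set
\[
\gamma(x,r)=r^{-1}\sup\big\{\dist(y,E):y\in(\Gamma\cup\Sigma)\cap B(x,r)\big\}\le1.
\]
Since $E\subset\Gamma\cap\Sigma$,
\begin{equation}\label{6.5}
|\delta(Y)-\delta_\Sigma(Y)|\le r\gamma(x,r)\quad\text{whenever }r>2|Y-x|.
\end{equation}
The set $\Gamma\cup\Sigma$ has length at least $t$ in each ball of radius $t$ centered on it. Hence
\[
\gamma(x,r)^2\le4r^{-2}\int_{(\Gamma\cup\Sigma)\cap B(x,2r)}\dist(y,E)\,d\H^1(y).
\]
We have $\int_E|x-y|^{-2}d\H^1(x)\le C/\dist(y,E)$, and so the Marcinkiewicz integral $\int_E\int_0^1\gamma(x,r)^2\frac{dr}r\,d\H^1(x)$ is finite. As $r\gamma(x,r)$ is nondecreasing in $r$, it also follows that $\gamma(x,r)\to0$ for almost every $x\in E$. Thus we can find $r_0>0$ and a compact set $E'\subset E$, of positive length and of diameter at most $r_0$, on which $\int_0^1\gamma(x,r)^2\frac{dr}r$ is bounded and $\gamma(x,r)\le1/10$ for $r\le4r_0$.

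Consider the sawtooth region
\[
O=\{X:\dist(X,E')<2\delta_\Sigma(X)<2r_0\}.
\]
By \eqref{6.5}, $|\delta-\delta_\Sigma|\le\delta_\Sigma/2$ on $O$. So $O\subset\Omega$ and $\overline O\cap(\Gamma\cup\Sigma)\subset E'$. Set $\wt w=\delta^{-1}$ on $O$ and $\wt w=\delta_\Sigma^{-1}$ elsewhere.

Let $z\in\Sigma$, and let $x$ be a point of $E'$ nearest to $z$. If $|X-z|\le2\delta_\Sigma(X)$ and $\mathfrak a(X)\ne0$, then $\delta_\Sigma(X)\le2r_0$ and $|X-x|\le C\delta_\Sigma(X)$. Hence $\mathfrak a(X)\le C\gamma(x,C\delta_\Sigma(X))$ by \eqref{6.5}. It follows that the integral of $\mathfrak a^2\delta_\Sigma^{-3}$ over the cone $\{|X-z|\le2\delta_\Sigma(X)\}$ is bounded uniformly in $z$. By Fubini's theorem, the Carleson condition holds.

Let $\wt\omega$ be the harmonic measure for $\dv\wt w\nabla$ on $\R^3\sm\Sigma$. We have shown that $u(X)=\wt\omega^X(E')$ is positive. The maximum principle gives $u\le(\sup u)\,u$, and so $\sup u=1$. If $X\notin O\cup\Sigma$, there is a ball of radius $\delta_\Sigma(X)$, centered on $\Sigma$ within distance $10\delta_\Sigma(X)$ of $X$, that misses $E'$. By the nondegeneracy of $\wt\omega$ and Harnack's inequality \cite{DFM2}, $u\le1-2c$ outside $O$. Then $(u-1+c)_+$ is a nonzero subsolution for $L$ in $\Omega$, which vanishes near $\Gamma\sm E'$. By \eqref{2.4}, $\omega^X(E')>0$ for some $X$. This is a contradiction.
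\end{proof}

\begin{proof}[Proof of Corollary \ref{C4}]
Given $x\in\Gamma$, let $z$ be a point of $\Gamma$ farthest from $x$. Add to $\Gamma$ the half-line that starts at $z$ and points away from $x$. The resulting set $\Gamma'$ satisfies \eqref{1.2}, and it has the same distance function as $\Gamma$ in $B=B(x,|x-z|/2)$. So Lemma \ref{decay} holds for $\Gamma$ in small balls, and the construction of Section \ref{S2} produces bounded solutions of the Dirichlet problem. The maximum principle also remains true. Indeed, $\log\delta$ is a supersolution by \eqref{2.1}, and it tends to $+\infty$ at infinity, so a bounded subsolution has the same supremum on $\Omega$ as on the bounded set $\{0<\delta\le1\}$. Thus $\omega^X$ is well defined and \eqref{2.4} holds.

It is now enough to check that a compact set $E\subset\Gamma\cap\frac14B$ of finite length has zero harmonic measure for $\Gamma$ (for all poles) if and only if it does for $\Gamma'$. Let $u(X)$ be the harmonic measure of $E$ for one of these two sets, and suppose that $u\not\equiv0$. As before, $\sup u=1$. The function $u$ tends to $0$ on the rest of the boundary, and $E$ does not separate $\R^3$, so $u<1$ everywhere. By compactness and the maximum principle, $u\le1-2c_1$ outside $\frac12B$, for some $c_1>0$. Then $(u-1+c_1)_+$ is a nonzero subsolution for the other operator as well, and \eqref{2.4} shows that $E$ is not null for it. The corollary follows from Theorems \ref{T1}, \ref{T2}, and \ref{T3}, applied to $\Gamma'$.
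\end{proof}

\end{document}
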